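\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\grM}{\mathfrak M}
\newcommand{\grm}{\mathfrak m}
\newcommand{\grN}{\mathfrak N}
\newcommand{\grn}{\mathfrak n}
\newcommand{\grP}{\mathfrak P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calL}{\mathcal L}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title[Pairs of diagonal cubic forms]{Pairs of diagonal cubic forms:\\ subconvexity without a Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Br\"udern and Wooley found a lower bound of the expected order for the number of integral zeros of pairs of diagonal cubic forms that have a block structure and at least $11$ variables. For one family in $12$ variables they had to assume the Riemann hypothesis for certain Hasse--Weil $L$-functions. We remove this assumption. The main step is a tenth moment estimate on the minor arcs, which also shows that all but $O(N^{0.665})$ of the natural numbers up to $N$ are sums of five positive cubes.
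\end{abstract}
\maketitle

\section{Introduction}
Square-root cancellation ordinarily confines the circle method to systems with more than six variables for each cubic equation. For pairs of diagonal cubic forms, a line of work that began with Davenport and Lewis \cite{DL} reached this limit of $13$ variables in the papers \cite{BW07a,BW07b} of Br\"udern and Wooley. The same authors \cite{BW14} then passed the limit for pairs whose variables fall into three suitable blocks, though one of the possible block patterns yielded only to an unproved hypothesis. Our purpose is to make their theorem unconditional.

Let $l,m,n$ be non-negative integers with $m\ge n$, and let $a_i,b_i,c_j,d_k$ be non-zero integers. Denote by $N(B)$ the number of solutions, in integers of absolute value at most $B$, of the system
\begin{equation}\label{1.1}
\sum_{i=1}^l a_ix_i^3+\sum_{j=1}^m c_jy_j^3=0,\qquad
\sum_{i=1}^l b_ix_i^3+\sum_{k=1}^n d_kz_k^3=0.
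\end{equation}
As in \cite{BW14}, put $s=l+m+n$ and $q_0^*=\min\{s-l,s-m,s-n\}$.

\begin{theorem}\label{t1}
Suppose that $s\ge 11$ and $q_0^*\ge 7$, and that \eqref{1.1} has a non-singular solution in $\mathbb Q_p$ for every prime $p$. Then $N(B)\gg B^{s-6}$.
\end{theorem}

When $(l,m,n)\ne(5,5,2)$, this is the unconditional part of \cite[Theorem 1.1]{BW14}, and we quote it from there. What we prove is the case $(l,m,n)=(5,5,2)$. Such systems are said in \cite{BW14} to be of type D. They are treated there under Hooley's Riemann Hypothesis, which gives an essentially optimal bound for the sixth moment of the cubic Weyl sum (see \cite{HB,Hoo}). The special case in which $\mathbf a$ and $\mathbf b$ are proportional was known unconditionally \cite[Theorem 10]{BW07b}.

The chief service of the hypothesis in \cite{BW14} is to bring a tenth moment over minor arcs below $B^6$ (see \cite[Lemma 6.3]{BW14}). We achieve this without it. Fix $\nu\in(0,1)$, let $\eta$ be a small positive number, and for large $P$ put $R=P^\eta$. Write $\calA(R)$ for the set of natural numbers with no prime factor exceeding $R$. With $e(z)=e^{2\pi iz}$, and with $p$ denoting a prime, define
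\begin{equation}\label{1.2}
g(\alpha)=\sum_{\nu P<x\le P}e(\alpha x^3),\qquad
K(\alpha)=\sum_{P^{1/7}<p\le P^{1/7}R}\ \sum_{\substack{w\le P/p\\ w\in\calA(R)}}e(\alpha p^3w^3).
\end{equation}
Each of these sums runs over a positive proportion of the integers up to $P$.

\begin{theorem}\label{t2}
Let $\mathfrak p$ be the set of $\alpha\in[0,1)$ such that $\|q\alpha\|>P^{-2}$ for all natural numbers $q\le P$. If $\eta$ is sufficiently small, then
\[
\int_{\mathfrak p}|g(\alpha)^4K(\alpha)^6|\dd\alpha\ll P^{6-1/200}.
\]
\end{theorem}

This estimate also bears on Waring's problem. Let $E_5(N)$ be the number of natural numbers up to $N$ that are not sums of five positive cubes.

\begin{theorem}\label{t3}
One has $E_5(N)\ll N^{2/3-1/600}$.
\end{theorem}

The sharpest earlier bounds that we know, due to Kawada and Wooley \cite{KW} and to Wooley \cite{Woo15}, have exponents marginally smaller than $5/7$. They correspond to an exponent close to $6+\frac17$ in Theorem \ref{t2}.

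Our method grows out of Vaughan's efficient differencing \cite{Vau86,Vau89}. Br\"udern \cite{Bru91}, and later Br\"udern and Wooley \cite{BW10}, used it to estimate eighth moments over minor arcs, and one may pass from these to a tenth moment by Weyl's inequality. We instead average $|g|^4$ directly over the fibres of the map $\alpha\mapsto p^3\alpha$. A mean square form of Vaughan's bound for differenced sums, derived in \S4, then gains a factor $P^{1/14}$. This gain is obtained in \S6, and it reduces the task to bounding the sixth moment of a smooth Weyl sum with an exponent below $3+\frac16$. The exponent $3.2487\ldots$ of \cite{Woo15} is too large, so in \S\S3 and 5 we prove what is needed. There we use the differencing with composite moduli from Wooley's work \cite{Woo95}, with a modulus chosen according to the size of the sum. Large values on the fibres of a power map also occur, for higher degrees, in Davidson's recent paper \cite{Dav}, which builds on work of Chow and Dietmann. Theorem \ref{t1} is deduced in \S7, and Theorem \ref{t3} in \S8.

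Integrals without limits are over $\mathbb R/\mathbb Z$. Statements involving $\eps$ are asserted for every $\eps>0$, and implicit constants may depend on $\eps$, $\eta$, $\nu$ and on fixed coefficients. We write $U\lesssim V$ when, for each $\eps>0$, one has $U\ll P^\eps V$ provided that $\eta$ is small enough in terms of $\eps$. Thus $\lesssim$ conceals bounded powers of $R$, of $\log P$ and of divisor functions. When a proof uses a cut-off involving $P^\eps$, we take $\eta$ so small that the factors concealed so far are negligible beside $P^\eps$. Since $\eps$ is arbitrary, bounded powers of $P^\eps$ may afterwards be absorbed into $\lesssim$.

\section{Preliminary considerations}
For $X\ge1$, define the height of a real number $\alpha$ by
\[
Z_X(\alpha)=\min\{q+X^3|q\alpha-a| : q\in\mathbb N,\ a\in\mathbb Z\}.
\]
The minimum is attained with $(a,q)=1$, and Dirichlet's theorem gives $Z_X(\alpha)\le 2X^{3/2}$. By \cite[Theorems 4.1, 4.2 and 7.3]{Vau97}, for any interval $J\subseteq(0,X]$ we have
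\begin{equation}\label{2.1}
\sum_{x\in J}e(\alpha x^3)\ll XZ_X(\alpha)^{-1/3}+Z_X(\alpha)^{1/2+\eps}.
\end{equation}

It is convenient to collect all the smooth Weyl sums that we need into one square function. For an interval $J$ and a prime $\pi\le R$, put
\[
f(\alpha;J,\pi)=\sum_{x\in J\cap\calA(\pi)}e(\alpha x^3).
\]
When $0<X\le P$, let $I_{ij}=(j2^i,(j+1)2^i]\cap(0,X]$, where $i,j\ge0$ and $2^i\le P$, and define
\[
h(\alpha;X)=\Bigl(\sum_{\pi\le R}\sum_{i,j}|f(\alpha;I_{ij},\pi)|^2\Bigr)^{1/2}.
\]
On expanding the squares, one finds that
\begin{equation}\label{2.2}
h(\alpha;X)^2=\sum_{1\le x,y\le X}\omega(x,y)e(\alpha(x^3-y^3)),\qquad 0\le\omega(x,y)\lesssim1.
\end{equation}
Hence orthogonality and Hua's lemma \cite[Lemma 2.5]{Vau97} give
\begin{equation}\label{2.3}
\int h(\alpha;X)^4\dd\alpha\lesssim X^2,\qquad \int h(\alpha;X)^8\dd\alpha\lesssim X^5.
\end{equation}
The integers in any subinterval of $(0,X]$ can be partitioned by $O(\log P)$ of the $I_{ij}$. So, if $J_1,J_2,\ldots$ are disjoint subintervals of $(0,X]$ and $\pi\le R$, then Cauchy's inequality shows that
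\begin{equation}\label{2.4}
\sum_t|f(\alpha;J_t,\pi)|^2\lesssim h(\alpha;X)^2.
\end{equation}

From now on the letters $m$ and $n$ no longer denote block sizes. We write $m\sim M$ for the condition $M<m\le MR$.

\begin{lemma}\label{l2.1}
When $1\le M\le X\le P$, one has
\[
h(\alpha;X)\lesssim M+\sum_{m\sim M}h(m^3\alpha;X/M).
\]
\end{lemma}

\begin{proof}
Let $\pi_m$ denote the least prime factor of $m$. Given $x\in\calA(\pi)$ with $x>M$, multiply its prime factors in decreasing order until the product exceeds $M$. This expresses $x$ uniquely as $mw$, with $m\in\calA(\pi)$, $M<m\le M\pi_m$ and $w\in\calA(\pi_m)$. Summing over such $m$, we have
\[
f(\alpha;I_{ij},\pi)=f(\alpha;I_{ij}\cap(0,M],\pi)+\sum_m f(m^3\alpha;m^{-1}I_{ij},\pi_m).
\]
For fixed $i$, the sets $m^{-1}I_{ij}$ are disjoint subintervals of $(0,X/M]$. The lemma follows from Minkowski's inequality and \eqref{2.4}.
\end{proof}

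Common factors of $x$ and $m$ obstruct differencing. We remove them by a descent, of the kind used in \cite{Dav,Woo95}. Let $\grP(X)$ be the set of $\alpha$ such that
\[
h(d^3\alpha;X/d)\le d^{-1/8}h(\alpha;X)\quad\text{for all }d\in\mathbb N.
\]
Given any $\alpha$ and $X\ge1$, choose $d\le X$ to maximise $d^{1/8}h(d^3\alpha;X/d)$. Then
\begin{equation}\label{2.5}
d^3\alpha\in\grP(X/d)\quad\text{and}\quad h(\alpha;X)\le d^{1/8}h(d^3\alpha;X/d).
\end{equation}

For an interval $J\subseteq(0,X]$, define the real-valued sums
\[
\Phi_m(\gamma;J)=\sum_{\substack{x,y\in J,\ x\ne y\\ x\equiv y\ ({\rm mod}\ m^3)}}e\Bigl(\gamma\,\frac{x^3-y^3}{m^3}\Bigr),\qquad
\Phi(\gamma)=\sum_{m\sim M}\Phi_m(\gamma;(0,X]).
\]
Let $\Phi^*(\gamma)$ be the sum obtained from $\Phi(\gamma)$ by attaching the weight $\omega(x,y)$ to each term.

\begin{lemma}\label{l2.2}
Suppose that $1\le M\le X\le P$. Then $\|\Phi\|_2+\|\Phi^*\|_2\lesssim X/M$. Moreover, for any bounded measurable function $\psi\ge0$ on $\mathbb R/\mathbb Z$, one has
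\[
\sum_{m\sim M}\int_{\grP(X)}h(\alpha;X)^2\psi(m^3\alpha)\dd\alpha\lesssim MX\int\psi+\Bigl|\int\Phi^*\psi\Bigr|.
\]
\end{lemma}

\begin{proof}
On writing $x-y=jm^3$ and $x+y=z$, we obtain
\begin{equation}\label{2.6}
(x^3-y^3)/m^3=\tfrac14j(3z^2+j^2m^6).
\end{equation}
If this equals $n\ne0$, then $j\mid4n$, and $(z,jm^3)$ is a representation of $4n/j$ by the form $3z^2+t^2$. Each frequency therefore occurs $\lesssim1$ times in $\Phi$. There are $\lesssim X^2M^{-2}$ terms altogether, and the first assertion follows from Parseval's identity.

Regard $h(\alpha;X)$ as the length of the vector $\mathbf f(\alpha)$ with entries $f(\alpha;I_{ij},\pi)$. Put $D=P^\eps$, and form $\mathbf f_m(\alpha)$ by deleting from each entry the terms with $(x,m)>D$. The indicator function of the deleted $x$ is
\[
\sum_{\substack{d\mid m\\ d>D}}\ \sum_{r\mid m/d}\mu(r)1_{dr\mid x}.
\]
By \eqref{2.4}, the part of $\mathbf f(\alpha)$ with $t\mid x$ has length $\lesssim h(t^3\alpha;X/t)$. For $\alpha\in\grP(X)$, it follows that $|\mathbf f-\mathbf f_m|\lesssim D^{-1/8}h(\alpha;X)$, and hence that $h(\alpha;X)\le2|\mathbf f_m(\alpha)|$.

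Now integrate $|\mathbf f_m(\alpha)|^2\psi(m^3\alpha)$ over the whole circle, first averaging over the $m^3$ points $\alpha$ with $m^3\alpha=\gamma$. This average selects the pairs with $x^3\equiv y^3\pmod{m^3}$. The residue of $x^3$ modulo $m^3$ determines $d=(x,m)$, and confines $x/d$ to $\lesssim1$ classes modulo $(m/d)^3$. When $d\le D$, it therefore confines $x$ to $\lesssim D^2$ classes modulo $m^3$. Apply Cauchy's inequality to these classes, and then restore the classes with $(x,m)>D$. The average of $|\mathbf f_m|^2$ is thus
\[
\lesssim D^2\sum_{\substack{1\le x,y\le X\\ x\equiv y\ ({\rm mod}\ m^3)}}\omega(x,y)e\Bigl(\gamma\,\frac{x^3-y^3}{m^3}\Bigr).
\]
The second assertion follows on summing over $m$ and separating the terms with $x=y$.
\end{proof}

\section{Large values of smooth Weyl sums}
Put $\sigma=\frac12(1+\sqrt{17})=2.5615\ldots$, so that $\sigma(\sigma-1)=4$.

\begin{lemma}\label{l3.1}
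Uniformly for $1\le X\le P$ and $W>0$, one has
\[
\meas\{\alpha:h(\alpha;X)^2\ge XW\}\lesssim W^{-\sigma}.
\]
\end{lemma}

\begin{proof}
Call $\theta$ admissible if this bound holds with $\theta$ in place of $\sigma$. By \eqref{2.3}, the exponent $2$ is admissible. We show that if $\theta\in[2,\sigma)$ is admissible, then so is
\[
\theta'=1+\frac{4\theta}{4+\theta}.
\]
The iterates of $2$ under this map increase to $\sigma$. As the set in question is empty for $W>P^2$, finitely many steps suffice for any given $\eps$, and the lemma will follow.

Put $V=(XW)^{1/2}$, and let $\mathcal E$ be the set of $\alpha\in\grP(X)$ with $h(\alpha;X)\ge V$. We claim that $\meas\mathcal E\lesssim W^{-\theta'}$. In proving this we may suppose that $P^\eps\le W\lesssim X$. Take $M=W^{\theta/(4+\theta)}$, so that
\[
M\le W^{2/5}\le X\quad\text{and}\quad (W/M)^\theta=M^4.
\]
Let $\psi(\gamma)$ equal $h(\gamma;X/M)$ when this is at least $VM^{-1}P^{-\eps}$, and equal $0$ otherwise. In Lemma \ref{l2.1}, the term $M$ and the terms discarded by this cut-off are negligible beside $V$. Hence
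\[
V\lesssim\sum_{m\sim M}\psi(m^3\alpha)\qquad(\alpha\in\mathcal E).
\]
Since $(V/M)^2=(X/M)(W/M)$ and $\theta$ is admissible, a dyadic dissection gives
\[
\int\psi^k\lesssim(V/M)^k(W/M)^{-\theta}=(V/M)^kM^{-4}\qquad(k=1,2).
\]
Lemma \ref{l2.2} and Schwarz's inequality now yield
\[
V^3\meas\mathcal E\lesssim MX\int\psi+XM^{-1}\|\psi\|_2\lesssim XVM^{-4}.
\]
Thus $\meas\mathcal E\lesssim W^{-1}M^{-4}=W^{-\theta'}$, as claimed.

Finally, if $h(\alpha;X)^2\ge XW$, then by \eqref{2.5} there is a $d\le X$ with $d^3\alpha\in\grP(X/d)$ and $h(d^3\alpha;X/d)^2\ge(X/d)Wd^{3/4}$. The map $\alpha\mapsto d^3\alpha$ preserves measure, so these $\alpha$ have total measure $\lesssim\sum_d(Wd^{3/4})^{-\theta'}\ll W^{-\theta'}$.
\end{proof}

Summing over dyadic ranges, and abbreviating $h(\alpha;X)$ to $h$, we deduce for fixed $k$ that
\begin{align}
\int_{h^2>XW}h^k\dd\alpha&\lesssim X^{k/2}W^{k/2-\sigma}\qquad(0<k<2\sigma),\label{3.1}\\
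\int_{h^2\le XW}h^k\dd\alpha&\lesssim X^{k/2}W^{k/2-\sigma}\qquad(k>2\sigma).\label{3.2}
\end{align}
In particular, the case $W=1$ of \eqref{3.1} implies that
\begin{equation}\label{3.3}
\int h(\alpha;X)^5\dd\alpha\lesssim X^{5/2}.
\end{equation}

\section{Differenced sums}
Throughout this section we suppose that $1\le X\le P$, and put
\[
M=X^{1/7},\qquad Q=X/M=M^6,\qquad Y=X/M^3=M^4.
\]
The next lemma is modelled on the estimates in \cite[\S3]{Vau89}. It is essential for \S6 that it bounds the sum of the squares of the $\Phi_m$, and not just their sum.

\begin{lemma}\label{l4.1}
For every interval $J\subseteq(0,X]$ and every real $\gamma$, one has
\[
\sum_{m\sim M}\Phi_m(\gamma;J)^2\lesssim MX^2\bigl(1+X/Z_Q(\gamma)\bigr)^{4/3}.
\]
\end{lemma}

\begin{proof}
Write $Z=Z_Q(\gamma)=q+Q^3|q\gamma-a|$, where $(a,q)=1$. Then $q\le2M^9$ and $|q\gamma-a|\le2M^{-9}$. By \eqref{2.6}, the sum $\Phi_m$ is twice the real part of a sum over $1\le j\le Y$ and $1\le z\le2X$, subject to the conditions that $\frac12(z\pm jm^3)$ be integers in $J$. We detect each condition by integrating against $\sum_{x\in J}e(-2x\theta)$, a function with $L^1$-norm $O(\log P)$. By Minkowski's inequality, it is then enough to estimate
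\[
\Sigma=\sum_{m\sim M}\Bigl|\sum_{j\le Y}S_j\,e(\tfrac14\gamma j^3m^6+\phi jm^3)\Bigr|^2,\quad\text{where}\quad
S_j=\sum_{z\le2X}e(\tfrac34\gamma jz^2+\theta z),
\]
uniformly in $\theta$ and $\phi$. The norm of a Gram matrix is at most its largest absolute row sum, and so, as in \cite{Bom},
\begin{equation}\label{4.1}
\Sigma\le\Bigl(\sum_{j\le Y}|S_j|^2\Bigr)\max_{m\sim M}\sum_{n\sim M}|T(m,n)|,
\end{equation}
where
\[
T(m,n)=\sum_{j\le Y}e\bigl(\tfrac14\gamma(m^6-n^6)j^3+\phi(m^3-n^3)j\bigr).
\]

Weyl differencing and a divisor estimate give
\[
\sum_{j\le Y}|S_j|^2\lesssim XY+\sum_{t\le6XY}\min\{X,\|\gamma t\|^{-1}\}.
\]
Since $X^2Y=Q^3$, it follows from \cite[Lemma 2.2]{Vau97} and the transference principle of \cite[\S2.8, Exercise 2]{Vau97} that
\begin{equation}\label{4.2}
\sum_{j\le Y}|S_j|^2\lesssim X^2Y/Z+XY+Z\ll XY(1+X/Z).
\end{equation}

For the second factor in \eqref{4.1} we use the cubic case of a theorem of Baker \cite[Theorem 5.1]{Bak}. It asserts that if $Y$ is large, and $\sum_{j\le Y}e(\beta j^3+\beta'j)$ has modulus $T\ge Y^{3/4+\eps}$, then there are integers $r\ge1$ and $b$ with $r+Y^3|r\beta-b|\ll Y^\eps(Y/T)^3$.

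The term $n=m$ and the terms with $|T(m,n)|\le P^\eps Y^{3/4}$ contribute $\lesssim Y$ to the row sum, because $MY^{3/4}=Y$. For any other $n$, put $\Delta=m^6-n^6$, so that $0<|\Delta|\lesssim M^6$. Baker's theorem supplies $r$ and $b$ with
\begin{equation}\label{4.3}
r+Y^3|r\Delta\gamma-4b|\lesssim(Y/|T(m,n)|)^3\le M^3P^{-3\eps}.
\end{equation}
Consequently
\[
|r\Delta a-4bq|\le r|\Delta|\,|q\gamma-a|+q|r\Delta\gamma-4b|\lesssim P^{-3\eps},
\]
and the integer on the left must vanish. Hence $q\mid r\Delta$, and $r\ge q/(q,\Delta)$. As $Y^3M^6=Q^3$, the left hand side of \eqref{4.3} is then
\[
\frac rq\bigl(q+Y^3|\Delta|\,|q\gamma-a|\bigr)\gtrsim\frac{|\Delta|}{(q,\Delta)}\cdot\frac Z{M^6}.
\]
Since $(m-n)(m+n)$ divides $\Delta$, we infer that
\[
|T(m,n)|\lesssim YM^2Z^{-1/3}\Bigl(\frac{(q,m-n)}{|m-n|}\Bigr)^{1/3}\Bigl(\frac{(q,m+n)}{m+n}\Bigr)^{1/3}.
\]
Now $\sum_{t\le2MR}(q,t)/t\lesssim1$, so by H\"older's inequality these $n$ contribute $\lesssim YM^{7/3}Z^{-1/3}$. The row sum in \eqref{4.1} is therefore $\lesssim Y(1+X/Z)^{1/3}$. Together with \eqref{4.2} and the relation $XY^2=MX^2$, this proves the lemma.
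\end{proof}

\begin{lemma}\label{l4.2}
Let $\psi$ be measurable, with $0\le\psi(\gamma)\le h(\gamma;Q)^4$. Then
\[
\int|\Phi|\psi\lesssim MX\int\psi+X^{8/3}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{l4.1} and Cauchy's inequality give $\Phi(\gamma)\lesssim MX(1+X/Z_Q(\gamma))^{2/3}$ in absolute value. This disposes of the $\gamma$ with $Z_Q(\gamma)>X$. For $1\le U\le X$, let $\mathfrak K(U)$ be the set where $Z_Q(\gamma)\le U$, and write $h=h(\gamma;Q)$. Since $MX^{5/3}Q=X^{8/3}$, a dyadic dissection reduces the lemma to the bound
\begin{equation}\label{4.4}
\int_{\mathfrak K(U)}h^4\dd\gamma\lesssim U^{2/3}Q.
\end{equation}

We follow the pruning argument of Br\"udern \cite{Bru88}. The set $\mathfrak K(U)$ is covered by the arcs $|\gamma-a/q|\le U/(qQ^3)$ with $1\le a\le q\le U$. On inserting \eqref{2.2} and summing over $a$, we find that
\[
\int_{\mathfrak K(U)}h^2\dd\gamma\lesssim UQ^{-3}\sum_{q\le U}\#\{x,y\le Q:q\mid x^3-y^3\}\lesssim U^2Q^{-2}+UQ^{-1}.
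\]
If $U\le Q$, then H\"older's inequality and \eqref{2.3} bound the integral in \eqref{4.4} by $(U/Q)^{2/3}(Q^5)^{1/3}$, up to concealed factors. If $U>Q$, we use \eqref{3.3} instead, and obtain $(U^2/Q^2)^{1/3}(Q^{5/2})^{2/3}$. Both quantities equal $U^{2/3}Q$.
\end{proof}

\section{Two sixth moments}
Put
\[
\delta=(2\sigma-4)/7=(\sqrt{17}-3)/7=0.16044\ldots.
\]

\begin{lemma}\label{l5.1}
When $1\le X\le P$, one has $\int h(\alpha;X)^6\dd\alpha\lesssim X^{3+\delta}$.
\end{lemma}

\begin{proof}
By \eqref{2.5}, the integral is at most
\[
\sum_{d\le X}d^{3/4}\int_{\grP(X/d)}h(\alpha;X/d)^6\dd\alpha.
\]
It therefore suffices to prove the bound with the integral restricted to $\grP(X)$, and we may suppose that $X\ge P^\eps$. Define $M$ and $Q$ as in \S4. By \eqref{3.2}, the set where $h(\alpha;X)^2\le XM^\sigma$ contributes
\[
\lesssim X^3M^{\sigma(3-\sigma)}=X^3M^{2\sigma-4}=X^{3+\delta}.
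\]

Let $\mathcal E$ be the remaining part of $\grP(X)$. Write $h(\gamma;Q)^4=\psi_0(\gamma)+\psi_1(\gamma)$, where $\psi_1$ is the restriction to the set on which $h(\gamma;Q)^2>QM^{\sigma-1}P^{-\eps}$. From \eqref{3.1} and \eqref{3.2} we have
\begin{equation}\label{5.1}
\begin{aligned}
\int\psi_1&\lesssim Q^2M^{(\sigma-1)(2-\sigma)}=Q^2M^{2\sigma-6},\\
\|\psi_0\|_2&\lesssim Q^2M^{(\sigma-1)(4-\sigma)/2}=Q^2M^{2\sigma-4}.
\end{aligned}
\end{equation}
For $\alpha\in\mathcal E$, the terms in Lemma \ref{l2.1} with $\psi_1(m^3\alpha)=0$ sum to $\lesssim(XM^\sigma P^{-\eps})^{1/2}$. Like the term $M$, they are negligible beside $h(\alpha;X)$. Hence $h(\alpha;X)^4\lesssim M^3\sum_{m\sim M}\psi_1(m^3\alpha)$ by H\"older's inequality, and Lemma \ref{l2.2} gives
\begin{equation}\label{5.2}
\int_{\mathcal E}h(\alpha;X)^6\dd\alpha\lesssim M^3\Bigl(MX\int\psi_1+\Bigl|\int\Phi^*\psi_1\Bigr|\Bigr).
\end{equation}

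We cannot estimate $\Phi^*$ pointwise. However, by \eqref{2.2} the function $\psi_0+\psi_1$ has non-negative Fourier coefficients, and therefore
\[
0\le\int\Phi^*(\psi_0+\psi_1)\lesssim\int\Phi(\psi_0+\psi_1).
\]
Estimate the two integrals involving $\psi_0$ by Schwarz's inequality and Lemma \ref{l2.2}, and apply Lemma \ref{l4.2} to $\int\Phi\psi_1$. This shows that
\[
\Bigl|\int\Phi^*\psi_1\Bigr|\lesssim XM^{-1}\|\psi_0\|_2+MX\int\psi_1+X^{8/3}.
\]
By \eqref{5.1}, the right hand side of \eqref{5.2} is thus
\[
\lesssim M^3\bigl(XQ^2M^{2\sigma-5}+X^{8/3}\bigr)=X^{3+\delta}+X^{65/21}.
\]
Since $65/21<3+\delta$, the proof is complete.
\end{proof}

For the rest of the paper we take $M=P^{1/7}$ and $Q=P/M$, and suppose that $R<M$. The products $pw$ in \eqref{1.2} are then distinct. Write
\[
K(\alpha)=\sum_{p\sim M}K_p(p^3\alpha),\quad\text{where}\quad K_p(\gamma)=\sum_{\substack{w\le P/p\\ w\in\calA(R)}}e(\gamma w^3).
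\]
By \eqref{2.4}, the sum $K_p(\gamma)$ and all its partial sums have modulus $\lesssim h(\gamma;Q)$.

\begin{lemma}\label{l5.2}
One has $\int|K(\alpha)|^6\dd\alpha\lesssim P^{23/7}$.
\end{lemma}

\begin{proof}
By Lemma \ref{l5.1}, the set on which $|K(\alpha)|\le2|K_p(p^3\alpha)|$ for some $p$ contributes $\lesssim MQ^{3+\delta}\le P^3$. Elsewhere we have $|K(\alpha)|\le2|K(\alpha)-K_p(p^3\alpha)|$ for every $p$, and so
\[
|K(\alpha)|^6\lesssim M^3\sum_{p\sim M}|K(\alpha)-K_p(p^3\alpha)|^2h(p^3\alpha;Q)^4.
\]
The sum $K(\alpha)-K_p(p^3\alpha)$ runs over integers coprime to $p$, and a unit has at most three cube roots modulo $p^3$. Average over the points with $p^3\alpha=\gamma$ and apply Cauchy's inequality, as in the proof of Lemma \ref{l2.2}. As $h(\gamma;Q)^4$ has non-negative Fourier coefficients, we may then extend the summations to all $x,y\le P$ and all $m\sim M$. With $\Phi$ defined for $X=P$, the resulting bound is
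\[
M^3\int\bigl(MP+|\Phi(\gamma)|\bigr)h(\gamma;Q)^4\dd\gamma\lesssim M^3(MPQ^2+P^{8/3})\ll P^{23/7},
\]
by \eqref{2.3} and Lemma \ref{l4.2}.
\end{proof}

\section{The tenth moment}
Our dissection takes account of the size of $g$. Define subsets of $\mathbb R/\mathbb Z$ by
\begin{align*}
\grM&=\{\theta:|g(\theta)|>P^{0.67}\text{ and }Z_P(\theta)\le P\},\\
\grm_1&=\{\theta:|g(\theta)|>P^{0.67}\text{ and }Z_P(\theta)>P\},
\end{align*}
and let $\grm$ be the complement of $\grM$. For a prime $p\sim M$, put
\[
\Upsilon_p(\gamma)=p^{-3}\sum_{\substack{\theta\in\grm_1\\ p^3\theta=\gamma}}|g(\theta)|^4.
\]
The following lemma is the central estimate of the paper.

\begin{lemma}\label{l6.1}
Uniformly in $\gamma$, one has $\sum_{p\sim M}\Upsilon_p(\gamma)\lesssim M^4P^2$.
\end{lemma}

\begin{proof}
Write $Z=Z_Q(\gamma)$. When $p^3\theta=\gamma$, the definition of the height shows that
\begin{equation}\label{6.1}
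Z_P(\theta)\le p^3Z_{P/p}(\gamma)\le p^3Z.
\end{equation}
If $\theta\in\grm_1$, then $Z_{P/p}(\gamma)>Pp^{-3}$. By \eqref{2.1}, the terms of $g(\theta)$ with $p\mid x$ then sum to $O(P^{2/3})$. Hence $|g(\theta)|$ is at most twice the modulus of the sum over $x$ coprime to $p$. On summing the square of the latter over all $p^3$ points of the fibre, and recalling that units have at most three cube roots, we obtain
\begin{equation}\label{6.2}
\sum_{\substack{\theta\in\grm_1\\ p^3\theta=\gamma}}|g(\theta)|^2\ll p^3\Gamma_p,\quad\text{where}\quad\Gamma_p=P+|\Phi_p(\gamma;(\nu P,P])|.
\end{equation}
By Lemma \ref{l4.1} and Cauchy's inequality,
\[
\sum_{p\sim M}\Gamma_p^2\lesssim MP^2(1+P/Z)^{4/3},\qquad \sum_{p\sim M}\Gamma_p\lesssim MP(1+P/Z)^{2/3}.
\]

Squaring \eqref{6.2} gives $\Upsilon_p(\gamma)\ll p^3\Gamma_p^2$, and this proves the lemma when $Z\ge P$. Suppose then that $Z<P$. For $\theta\in\grm_1$, it follows from \eqref{2.1} and \eqref{6.1} that $|g(\theta)|^2\lesssim Z_P(\theta)\lesssim M^3Z$. So $\Upsilon_p(\gamma)\lesssim M^3Z\Gamma_p$, and
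\[
\sum_{p\sim M}\Upsilon_p(\gamma)\lesssim M^4PZ(P/Z)^{2/3}\le M^4P^2.\qedhere
\]
\end{proof}

Since $\mathfrak p\subseteq\grm$, the next lemma contains Theorem \ref{t2}.

\begin{lemma}\label{l6.2}
Let $a$ and $b$ be fixed non-zero integers, and suppose that $Z_P(\lambda)\le R$. If $\eta$ is sufficiently small, then
\[
\int_{a\alpha\in\grm}|g(a\alpha)^4K(b\alpha+\lambda)^6|\dd\alpha\ll P^{6-1/200}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l5.2}, the set where $|g(a\alpha)|\le P^{0.67}$ contributes $\lesssim P^{2.68+23/7}<P^{5.97}$. It remains to consider the $\alpha$ with $a\alpha\in\grm_1$. Write $\lambda=r/q+\xi$, where $q\le R$ and $|\xi|\le RP^{-3}$. Partial summation gives
\[
|K_p(p^3(b\alpha+\lambda))|\lesssim h(p^3b\alpha+p^3r/q;Q).
\]
Hence, by H\"older's inequality,
\[
|K(b\alpha+\lambda)|^6\lesssim M^5\sum_{p\sim M}\psi(p^3\alpha),\quad\text{where}\quad\psi(\gamma)=\sum_{j=1}^qh(b\gamma+j/q;Q)^6.
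\]
For large $P$ we have $p\nmid a$. As $\alpha$ runs over the points with $p^3\alpha=\gamma$, the point $\theta=a\alpha$ therefore runs over those with $p^3\theta=a\gamma$. By Lemmata \ref{l6.1} and \ref{l5.1}, the remaining contribution is thus
\[
\lesssim M^5\int\psi(\gamma)\sum_{p\sim M}\Upsilon_p(a\gamma)\dd\gamma\lesssim M^9P^2Q^{3+\delta}=P^{(41+6\delta)/7}.
\]
The last exponent is $5.99466\ldots$, which is less than $6-\frac1{200}$.
\end{proof}

We now fix $\eta$ in accordance with Lemma \ref{l6.2}, and make no further use of the symbol $\lesssim$. Let $S(q,r)=\sum_{x=1}^qe(rx^3/q)$, and let $\kappa$ be the multiplicative function with
\[
\kappa(p^{3u+1})=3p^{-u-1/2},\qquad\kappa(p^{3u+2})=\kappa(p^{3u+3})=p^{-u-1}\qquad(u\ge0).
\]
By \cite[Lemmata 4.3--4.5]{Vau97}, one has $q^{-1}S(q,r)\ll\kappa(q)\ll q^{-1/3}$ when $(r,q)=1$. The companion of Lemma \ref{l6.2} on $\grM$ is a variant of \cite[Lemma 9]{BW07a}.

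\begin{lemma}\label{l6.3}
Let $a$ and $b$ be fixed non-zero integers. Uniformly for real $\lambda$ and $U\ge1$, one has
\[
\int_{\substack{a\alpha\in\grM\\ Z_P(a\alpha)\ge U}}|g(a\alpha)^2K(b\alpha+\lambda)^3|\dd\alpha\ll P^2U^{-1/18}.
\]
\end{lemma}

\begin{proof}
Let $\theta\in\grM$, and write $\theta=r/q+\beta$, where $r/q$ attains the height of $\theta$. Then $q\le P$, and the error term in \cite[Theorem 4.1]{Vau97} is $O(P^{1/2+\eps})$. This is small beside $|g(\theta)|$, so that
\[
g(\theta)\ll P\kappa(q)(1+P^3|\beta|)^{-1}\ll PZ_P(\theta)^{-1/3}.
\]
For $q\le P$ and any real $\lambda'$, orthogonality gives
\begin{align*}
\sum_{r=1}^{|a|q}\Bigl|K\Bigl(\frac{br}{aq}+\lambda'\Bigr)\Bigr|^2&\ll q\,\#\{x,y\le P:q\mid b(x^3-y^3)\}\\
&\ll P^2\sum_{r=1}^q|q^{-1}S(q,br)|^2\ll P^2\sum_{d\mid q}d\kappa(d)^2.
\end{align*}
Integrating over $\beta$, we deduce that
\[
\int_{a\alpha\in\grM}|g(a\alpha)|^{11/5}|K(b\alpha+\lambda)|^2\dd\alpha\ll P^{6/5}\sum_{q=1}^\infty\kappa(q)^{11/5}\sum_{d\mid q}d\kappa(d)^2\ll P^{6/5},
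\]
because the Euler factors of the series are $1+O(p^{-11/10})$. Also, by orthogonality and Vaughan's eighth moment estimate \cite[Theorem 2]{Vau86}, one has $\int|K|^8\ll P^5$. Now write
\[
|g|^2|K|^3=|g|^{1/6}\bigl(|g|^{11/5}|K|^2\bigr)^{5/6}\bigl(|K|^8\bigr)^{1/6}.
\]
H\"older's inequality bounds the integral in the lemma by $O\bigl((PU^{-1/3})^{1/6}P\cdot P^{5/6}\bigr)$, as required.
\end{proof}

We combine the last two lemmata in the form in which they will be used.

\begin{lemma}\label{l6.4}
Let $e_i$ and $t_i$ $(1\le i\le5)$ be fixed integers with $e_i\ne0$, suppose that $Z_P(\lambda)\le\log P$, and put
\[
E(\alpha)=\prod_{i=1}^2g(e_i\alpha+t_i\lambda)\prod_{j=3}^5K(e_j\alpha+t_j\lambda).
\]
Then $|E|\le E_1+E_2$, for non-negative functions $E_1$ and $E_2$ with
\[
\int E_1\ll P^2\quad\text{and}\quad\int E_2^2\ll P^{6-1/200}.
\]
When $\lambda=0$, the integral of $E_1$ over the set where $Z_P(\alpha)\ge U$ is $O(P^2U^{-1/18})$.
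\end{lemma}

\begin{proof}
The function $|E(\alpha)|$ is at most the sum of the six products
\[
|g(e_i\alpha+t_i\lambda)^2K(e_j\alpha+t_j\lambda)^3|\qquad(1\le i\le2,\ 3\le j\le5).
\]
Assign such a product to $E_1$ when $e_i\alpha+t_i\lambda\in\grM$, and to $E_2$ otherwise. A translation of $\alpha$ turns it into $|g(e_i\alpha)^2K(e_j\alpha+\lambda')^3|$, where $\lambda'=(t_je_i-t_ie_j)\lambda/e_i$ has height $O(\log P)$. The first two bounds now follow from Lemmata \ref{l6.3} and \ref{l6.2}. For the last, observe that $Z_P(\alpha)\le|e_i|Z_P(e_i\alpha)$.
\end{proof}

\section{Systems of type D}
Consider a system \eqref{1.1} with block sizes $(5,5,2)$ that has non-singular $p$-adic solutions for all $p$, and put $P=B$. Changing the sign of a variable does not alter $N(B)$, so we may suppose that $d_1,d_2>0$. Choose non-zero real numbers $x_i$ with $\sum b_ix_i^3<0$. These extend to a real solution of \eqref{1.1} in which every $y_j$ is non-zero and $z_1,z_2>0$, and this solution is non-singular. After changing the signs of some $x_i$ and $y_j$ and rescaling, we may suppose that it lies in $(\nu,1)^{12}$ for some $\nu>0$. We use this $\nu$ in \eqref{1.2}, and put
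\begin{gather*}
F(\alpha,\beta)=\prod_{i=1}^2g(a_i\alpha+b_i\beta)\prod_{i=3}^5K(a_i\alpha+b_i\beta),\\
G(\alpha)=\prod_{j=1}^2g(c_j\alpha)\prod_{j=3}^5K(c_j\alpha),\qquad H(\beta)=g(d_1\beta)g(d_2\beta).
\end{gather*}
By orthogonality,
\begin{equation}\label{7.1}
N(B)\ge\int G(\alpha)\Psi(\alpha)\dd\alpha,\quad\text{where}\quad\Psi(\alpha)=\int F(\alpha,\beta)H(\beta)\dd\beta.
\end{equation}
Here $\Psi(\alpha)=\sum_u w(u)e(u\alpha)$, where $w(u)$ counts the solutions $(\mathbf x,\mathbf z)$ of the second equation in \eqref{1.1} with $\sum a_ix_i^3=u$, the variables being restricted as in $F$ and $H$.

Put $\calL=(\log P)^{1/100}$. Let $\grN$ be the union of the arcs $|\alpha-a/q|\le\calL P^{-3}$ with $q\le\calL$ and $(a,q)=1$, and let $\grn$ be its complement in $\mathbb R/\mathbb Z$. Then $Z_P(\alpha)\le\log P$ on $\grN$, and $Z_P(\alpha)>\calL$ on $\grn$.

\begin{lemma}\label{l7.1}
For all $\alpha$ one has $\Psi(\alpha)\ll P^4$. Uniformly for $\alpha\in\grN$, one has
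\[
\int_\grn|F(\alpha,\beta)H(\beta)|\dd\beta\ll P^4\calL^{-2/3}.
\]
\end{lemma}

\begin{proof}
For $\alpha\in\grN$, Lemma \ref{l6.4} applies to $F(\alpha,\beta)$ as a function of $\beta$. Hua's lemma gives $\|H\|_2\ll P^{1+\eps}$. So, for any measurable set $\mathfrak B$,
\[
\int_{\mathfrak B}|F(\alpha,\beta)H(\beta)|\dd\beta\ll P^2\sup_{\beta\in\mathfrak B}|H(\beta)|+P^{4-1/400+\eps}.
\]
By \eqref{2.1} we have $H(\beta)\ll P^2\calL^{-2/3}$ on $\grn$, and this gives the second assertion. Taking $\alpha=0$ and $\mathfrak B=\mathbb R/\mathbb Z$ shows that $\Psi(0)\ll P^4$. The first assertion follows, since $w(u)\ge0$.
\end{proof}

The next lemma takes the place of the arithmetic smoothing in \cite{BW14}, and it is here that the convexity barrier is passed.

\begin{lemma}\label{l7.2}
One has $\|\Psi\|_2\ll P^{3+\eps}$.
\end{lemma}

\begin{proof}
For $0<v\ll P^3$, the equation $d_1z_1^3+d_2z_2^3=v$ has $O(P^\eps)$ integral solutions. When the form is reducible, this follows from a divisor estimate. When it is irreducible, it follows from the theorem of Bombieri and Schmidt \cite{BS} that there are $O(3^t)$ primitive solutions, where $t$ is the number of primes dividing $v$. The value $v=0$ does not arise, as the $d_k$ and $z_k$ are positive.

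Hence $w(u)\ll P^\eps r(u)$, where $r(u)$ is defined by $F(\alpha,0)=\sum_ur(u)e(u\alpha)$. By Parseval's identity and Lemmata \ref{l6.4} and \ref{l7.1}, we conclude that
\[
\|\Psi\|_2^2\ll P^\eps\sum_uw(u)r(u)\le P^\eps\int|\Psi(\alpha)F(\alpha,0)|\dd\alpha\ll P^\eps\bigl(P^6+P^3\|\Psi\|_2\bigr).
\]
The lemma follows.
\end{proof}

Apply Lemma \ref{l6.4} to $G$. In view of Lemmata \ref{l7.1} and \ref{l7.2}, it gives
\[
\int_\grn|G(\alpha)\Psi(\alpha)|\dd\alpha\ll P^6\calL^{-1/18}+P^{6-1/400+\eps}.
\]
Since $\grN$ has measure $O(\calL^3P^{-3})$, it also gives $\int_\grN|G|\ll P^2$. From \eqref{7.1} and the second part of Lemma \ref{l7.1}, we therefore obtain
\begin{equation}\label{7.2}
N(B)\ge\int_\grN\int_\grN F(\alpha,\beta)G(\alpha)H(\beta)\dd\alpha\dd\beta+O(P^6\calL^{-1/18}).
\end{equation}

\begin{lemma}\label{l7.3}
The double integral in \eqref{7.2} is $\gg P^6$.
\end{lemma}

\begin{proof}
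Write $S^*(a/q)=q^{-1}S(q,a)$ and $v_t(\xi)=\int_t^1e(\xi x^3)\dd x$. Suppose that $q\le\calL^2$ and $\xi\ll\calL$. Then \cite[Theorem 4.1]{Vau97} shows that
\[
g(a/q+\xi P^{-3})=PS^*(a/q)v_\nu(\xi)+O(\log P).
\]
Next apply the major arc approximation for smooth Weyl sums \cite[Lemma 5.4]{Vau89} to each $K_p$, noting that $S(q,ap^3)=S(q,a)$ because $p>q$. With $\rho$ denoting Dickman's function, this gives
\begin{equation}\label{7.3}
K(a/q+\xi P^{-3})=CPS^*(a/q)v_0(\xi)+O\bigl(P(\log P)^{-1/2}\bigr),
\end{equation}
where
\[
C=\sum_{p\sim M}\frac1p\,\rho\Bigl(\frac{\log(P/p)}{\log R}\Bigr).
\]
As $\eta$ is fixed, Mertens' theorem shows that $C\asymp1$.

The set $\grN\times\grN$ has measure $O(\calL^6P^{-6})$, and so the double integral equals
\[
\bigl(C^6\mathfrak S(\calL)\mathfrak J(\calL)+o(1)\bigr)P^6.
\]
Here $\mathfrak S(\calL)$ is the sum of
\[
\prod_{i=1}^5S^*(a_i\alpha+b_i\beta)\prod_{j=1}^5S^*(c_j\alpha)\prod_{k=1}^2S^*(d_k\beta)
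\]
over those $\alpha,\beta\in\mathbb Q/\mathbb Z$ whose denominators are at most $\calL$, and $\mathfrak J(\calL)$ is the integral over $[-\calL,\calL]^2$ of the corresponding product of the functions $v_\nu$ and $v_0$.

We have
\[
\sum_{\theta\in\mathbb Q/\mathbb Z}|S^*(\theta)|^5\ll\sum_{q=1}^\infty q\kappa(q)^5<\infty\quad\text{and}\quad\int_{-\infty}^\infty|v_t(\xi)|^5\dd\xi<\infty,
\]
the latter because $v_t(\xi)\ll(1+|\xi|)^{-1/3}$. Estimate trivially the two factors involving $d_k$. Then apply H\"older's inequality, first in $\beta$ to the first five factors, and afterwards in $\alpha$ to the next five. This shows that the completed series $\mathfrak S$ and the completed integral $\mathfrak J$ converge absolutely.

Consequently $\mathfrak S$ is the absolutely convergent product of the $p$-adic densities of \eqref{1.1}. Each density is positive, by our hypothesis and Hensel's lemma, and so $\mathfrak S>0$. By Fourier inversion, the image of Lebesgue measure on the underlying box under the two cubic forms has a continuous density, and its value at the origin is $\mathfrak J$. The interior of the box contains a non-singular real solution, so $\mathfrak J>0$ by the implicit function theorem.
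\end{proof}

By \eqref{7.2} and Lemma \ref{l7.3}, we have $N(B)\gg B^6$ for systems of type D. All other systems are covered by \cite[Theorem 1.1]{BW14}, and Theorem \ref{t1} is proved.

\section{Further applications}
We first prove Theorem \ref{t3}. Take $P=N^{1/3}$ and $\nu=\frac12$. For $N/2<n\le N$, put
\[
r(n;\mathfrak B)=\int_{\mathfrak B}g(\alpha)^2K(\alpha)^3e(-n\alpha)\dd\alpha.
\]
The approximations in the proof of Lemma \ref{l7.3} give, uniformly in $n$,
\[
r(n;\grN)=\bigl(C^3\mathfrak S_5(n)\mathfrak J_5(n/N)+o(1)\bigr)P^2.
\]
Here $\mathfrak S_5(n)$ is the singular series for five cubes, which is $\gg1$ by \cite[Theorem 4.6]{Vau97}. The function $\mathfrak J_5$ is the density of $x_1^3+\dots+x_5^3$ on $(\frac12,1)^2\times(0,1)^3$, which is continuous and positive on $[\frac12,1]$. Thus $r(n;\grN)\gg P^2$. Lemma \ref{l6.3} shows that $r(n;\grn\cap\grM)=o(P^2)$. If $n$ is not a sum of five positive cubes, we must therefore have $|r(n;\grn\cap\grm)|\gg P^2$. By Bessel's inequality and Lemma \ref{l6.2}, the number of such $n$ is
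\[
\ll P^{-4}\int_\grm|g(\alpha)^4K(\alpha)^6|\dd\alpha\ll P^{2-1/200}=N^{2/3-1/600}.
\]
Summation over dyadic intervals completes the proof.

We close with what remains open. One would like the conclusion of Theorem \ref{t1} for every pair of diagonal cubic forms in $11$ or $12$ variables in which each non-trivial linear combination of the forms involves at least seven variables. We have not achieved this. The condition $q_0^*\ge7$ also requires that the blocks $\mathbf y$ and $\mathbf z$ in \eqref{1.1} together contain seven variables, and our argument depends on it. The first untreated pattern with a block of five is $(6,5,1)$. There the argument of Lemma \ref{l7.2} gives at best $\|\Psi\|_2\ll P^{7/2+\eps}$, and even square-root cancellation in $G$ would then leave an error term as large as the main term.

\end{document}
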